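\documentclass[10pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Conj}[Thm]{Conjecture}

\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fV}{\mathfrak{V}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}

\title[The equation $x^r+y^r=Cz^p$]{The generalized Fermat equation $x^r+y^r=Cz^p$ for almost all prime exponents}
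\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $r\geq 31$ be a prime and $C$ a positive integer which is not a sum of two coprime $r$-th powers.
We prove that, for all primes $p$ outside a set of Dirichlet density zero, the equation $x^r+y^r=Cz^p$ has no solution with $\gcd(x,y)=1$ and $z\neq 0$.
For $C=1$ and almost all $p$, we eliminate every newform without complex multiplication in Darmon's program.
No space of Hilbert modular forms is computed.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $r\geq 5$ and a positive integer $C$. We consider the equation
\begin{equation}\label{eq}
x^r+y^r=Cz^p
\end{equation}
for a varying prime $p$. By a \emph{solution} we mean a triple of integers with $\gcd(x,y)=1$ and $z\neq 0$. It is \emph{non-trivial} if also $xy\neq 0$.
The following statement is a consequence of the $abc$ conjecture. For $C=1$ it is an asymptotic form of a case of Beal's conjecture.

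\begin{Conj}\label{conj}
If $p$ is large in terms of $r$ and $C$, then every solution of \eqref{eq} has $z=\pm1$.
\end{Conj}

Freitas \cite{Fr1} attached Frey curves over the abelian totally real field $K=\Q(\zeta_r)^+$ to solutions of \eqref{eq}.
Modularity is no longer an obstacle to using them: for $r\geq 11$, every elliptic curve over $K$ is modular by a theorem of Yoshikawa \cite{Yo}.
Modularity is also available for Frey varieties of higher dimension in Darmon's program \cite{Da}, by \cite{BCDF2} and \cite{MPV}.

The remaining difficulty is to eliminate the Hilbert newforms produced by level lowering.
This is usually done by computing them, which is feasible only for small $r$ and $C$; see \cite{BCDF1,BCDF2}.
For general $r$, the results known to us restrict either $C$ or the solutions.
For infinitely many $C$ and a positive density of $p$, Freitas--Najman \cite{FN} exclude the solutions with $2\mid x+y$ or $r\mid x+y$.
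Freitas \cite{Fr2} finds infinitely many $C$ for which there is no non-trivial solution for large $p$.
The preprint \cite{Leg} treats solutions with $z$ odd and divisible by $r$.

Our purpose is to carry out the elimination for every $r\geq 31$ and every $C$, at the cost of a density zero set of exponents.
Below, \emph{almost all} primes means all primes outside a set of Dirichlet density zero.

\begin{Thm}\label{main}
Let $r\geq 31$ be a prime. Let $C$ be a positive integer which is not of the form $a^r+b^r$ with coprime $a,b\in\Z$.
Then \eqref{eq} has no solution for almost all primes $p$.
\end{Thm}

The hypothesis on $C$ is necessary, since otherwise $(a,b,1)$ is a solution for every $p$.
It holds, for example, if $3\leq C\leq 2^r-2$, or if $C\geq 3$ has no prime factor congruent to $1$ modulo $r$.

For $C=1$, the solution $(1,0,1)$ prevents the elimination of all newforms.
Darmon's strategy is to use a Frey variety which has complex multiplication (CM) at this solution.
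One such variety is the Jacobian $J(x,y)$ of Kraus' curve
\begin{equation}\label{kraus}
Y^2=X\prod_{j=1}^{(r-1)/2}\bigl(X^2+(2-\zeta_r^j-\zeta_r^{-j})xy\bigr)+y^r-x^r .
\end{equation}
It is defined over $\Q$, and over $K$ it has real multiplication by $K$.
So it gives a representation $\bar\rho_{J,\fp}:G_K\to\GL_2(\F_\fp)$ for each prime $\fp$ of $K$.

\begin{Thm}\label{mainone}
Let $r\geq 31$ be a prime. For almost all primes $p$, every non-trivial solution of $x^r+y^r=z^p$ has the following properties.
\begin{enumerate}
\item The integer $z$ is prime to $2r$.
\item Normalize the solution, by interchanging $x,y$ and changing signs, so that $2\mid x$ and $y\equiv 1 \bmod 4$. Put $J=J(x,y)$.
Then $\End_{\bar K}(J)\otimes\Q=K$, and for every $\fp\mid p$ the representation $\bar\rho_{J,\fp}$ is irreducible and arises from a CM newform.
In particular, its image lies in the normalizer of a Cartan subgroup.
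\end{enumerate}
\end{Thm}

The Cartan case of Darmon's big image conjecture \cite[Conjecture 4.1]{Da}, in the form stated in \cite[\S1]{BCDF2}, concerns abelian varieties $A/\Q$ of $\GL_2$-type over $K$ with $\End_K(A)\otimes\Q=\End_{\bar K}(A)\otimes\Q\simeq K$.
It predicts that $\bar\rho_{A,\fp}(G_K)$ is not contained in the normalizer of a Cartan subgroup once $\fp$ is large in terms of $K$. We thus obtain:

\begin{Cor}\label{beal}
Let $r\geq 31$ be a prime. If the Cartan case of Darmon's conjecture holds for $K$, then $x^r+y^r=z^p$ has no non-trivial solution for almost all primes $p$.
\end{Cor}

Billerey--Chen--Dieulefait--Freitas \cite{BCDF2} point out that Darmon's conjecture leaves open the elimination of the newforms without CM (see also \cite{CPV}).
They perform this elimination for $r=5$ and all $p>5$ by computation.

\begin{Rem}
These results fall short of Conjecture \ref{conj} in two ways.
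The exceptional set of exponents may be infinite, and our proof does not determine it.
Also, when $C$ is a sum of two coprime $r$-th powers, we do not exclude solutions with $|z|>1$ unconditionally.
\end{Rem}

We now outline the proofs. We call a set of primes \emph{thin} if it has natural density zero.
We call a prime $v$ \emph{auxiliary for $p$} if
\[
v\equiv 1 \bmod rp\qquad\text{and}\qquad v^{0.53}\leq p .
\]
Then the group of $p$-th powers in $\F_v^\times$ has order at most $v^{0.47}$, and $4\sqrt v<p$ if $p$ is large.
Primes of this kind go back to Sophie Germain.
Adleman--Heath-Brown \cite{AH} and Fouvry \cite{Fo} used them on average for the first case of Fermat's Last Theorem.
Kraus \cite{Kr} brought them into the modular method, as a test to be run on a computer for each $p$.
We show that such a test succeeds for almost all $p$.

The first step, in Section \ref{small}, concerns rational functions whose values modulo $v$ all have small order.
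Let $L\subset\bar\Q$ be a number field and $Z\subset\mathcal{O}_L$ a finite set. Consider $m\geq2$ functions
\begin{equation}\label{gi}
g_i(t)=c_i\prod_{\xi\in Z}(t-\xi)^{e_{i\xi}},\qquad c_i\in L^\times,\quad \sum_{\xi\in Z} e_{i\xi}=0,
\end{equation}
whose exponent vectors $(e_{i\xi})_\xi\in\Z^Z$ are linearly independent.
A \emph{torsion point} is a point of $\mathbb{P}^1(\bar\Q)\setminus Z$ at which every $g_i$ is a root of unity.

\begin{Prop}\label{order}
Let $0<\theta<m/(2m+2)$. For all primes $v$ outside a thin set, the following holds for every prime $\fV\mid v$ of $\bar\Z$.
Suppose that $s\in\mathbb{P}^1(\bar\Z/\fV)$ is not the reduction of a point of $Z$, and that the values $g_i(s)$ generate a group of order at most $v^\theta$.
Then $s$ is the reduction of a torsion point.
\end{Prop}

The admissible exponent tends to $1/2$ as $m$ grows, and \eqref{eq} supplies $m=(r+1)/2$ functions whose values at $x/y$ are $p$-th powers.
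In the second step, in Section \ref{pfaux}, we show that their torsion points are rational, and we use modularity to keep $x/y$ away from $Z$ modulo $v$. The outcome is:

\begin{Thm}\label{aux}
Let $r\geq 31$ be a prime and $C\geq1$. There is a thin set $\mathcal V$ with the following property.
Let $p$ be a large prime, $v\notin\mathcal V$ an auxiliary prime for $p$, and $(x,y,z)$ a solution of \eqref{eq}.
Then $v\nmid x^r+y^r$, and there are coprime integers $a,b$ such that
\[
a^r+b^r=C,\qquad bx\equiv ay \bmod v,\qquad\text{and}\qquad r\mid x+y\iff r\mid a+b .
\]
\end{Thm}

The last step, in Section \ref{pfmain}, deduces from a theorem of Mikawa that almost every $p$ has an auxiliary prime outside any given thin set.
This proves Theorem \ref{main}. The bound $r\geq31$ is what makes Mikawa's exponent compatible with Proposition \ref{order}.
Theorem \ref{mainone} is proved in Section \ref{pfmainone}.

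\section{Values of small order modulo primes}\label{small}

In this section we prove Proposition \ref{order}.
Passing from small orders modulo primes to unlikely intersections by means of resultants is an idea found in \cite{CKSZ} and \cite{KMS}.
To approach the exponent $1/2$, we use only the two shortest multiplicative relations among the $m$ values.
We need the following theorem of Bombieri--Masser--Zannier.

\begin{Thm}[{\cite[Theorem 2]{BMZ}}]\label{bmz}
Let $\mathcal C\subset\mathbb G_{\mathrm m}^m$ be an irreducible curve over $\bar\Q$ which lies in no translate of a proper subtorus.
Then only finitely many points of $\mathcal C(\bar\Q)$ lie in the union of the algebraic subgroups of codimension at least $2$.
\end{Thm}

For $n\in\Z^m$, write $g^n=\prod g_i^{n_i}$ and $|n|=\max|n_i|$. Implied constants in this section depend only on the $g_i$ and on $\theta$.
By our assumption on the exponent vectors, $g^n$ is non-constant for $n\neq0$.
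Let $\Sigma$ be the union of $Z$ and the set of $\tau\in\bar\Q\setminus Z$ such that $g^n(\tau)=g^{n'}(\tau)=1$ for two linearly independent vectors $n,n'$.
By Theorem \ref{bmz}, $\Sigma$ is finite. We enlarge $L$ so that $\Sigma\subset L$.

Write $g_i=G_i/H_i$, where $G_i,H_i\in\mathcal O_L[t]$ have all their roots in $Z$.
We discard the finitely many $v$ above which a point of $\Sigma$ is not integral or a leading coefficient of some $G_i$ or $H_i$ is not a unit.

\begin{Lem}\label{res}
Let $n,n'\in\Z^m$ be linearly independent. There is a set of $O(|n||n'|)$ primes such that the following holds for $v$ outside this set and $\fV\mid v$.
If $s\in\bar\Z/\fV$ is not the reduction of a point of $Z$ and $g^n(s)=g^{n'}(s)=1$, then $s$ is the reduction of a point of $\Sigma$.
\end{Lem}

\begin{proof}
Put $n_i^\pm=\max(\pm n_i,0)$ and
\[
P_n=\prod_i G_i^{n_i^+}H_i^{n_i^-}-\prod_i G_i^{n_i^-}H_i^{n_i^+}\in\mathcal O_L[t].
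\]
This is a non-zero polynomial of degree $O(|n|)$, and all conjugates of its coefficients are bounded by $e^{O(|n|)}$.
Write $P_n=P_n^*\prod_{\tau\in\Sigma}(t-\tau)^{e_\tau}$, where $P_n^*$ has no root in $\Sigma$.
Gauss norms and Mahler measures are multiplicative, and they are at least $1$ on monic polynomials.
Hence $P_n^*\in\mathcal O_L[t]$, and its degree and coefficients obey bounds of the same form.

A common root of $P_n$ and $P_{n'}$ in $\bar\Q$ belongs to $\Sigma$. So $P_n^*$ and $P_{n'}$ have no common root.
Let $R$ be their resultant, or let $R=P_n^*$ if $P_n^*$ is constant.
Then $R$ is a non-zero element of $\mathcal O_L$ in the ideal $(P_n^*,P_{n'})$ of $\mathcal O_L[t]$.
By Hadamard's inequality its conjugates are bounded by $e^{O(|n||n'|)}$, so its norm has $O(|n||n'|)$ prime factors.
If $s$ is as in the statement but is not the reduction of a point of $\Sigma$, then $P_n^*(s)=P_{n'}(s)=0$. Thus $v$ is one of these prime factors.
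\end{proof}

\begin{proof}[Proof of Proposition \ref{order}]
We count the primes $v\leq X$ for which the assertion fails for some $\fV$ and $s$. Put $D=X^\theta$ and $Y=D^{2/m}$.

Suppose first that $s$ is not the reduction of a point of $\Sigma\cup\{\infty\}$.
The lattice $\{n\in\Z^m: g^n(s)=1\}$ has index at most $D$.
By Minkowski's second theorem, its successive minima for the norm $|\cdot|$ satisfy
\[
(\lambda_1\lambda_2)^{m/2}\leq\lambda_1\cdots\lambda_m\leq D .
\]
So it contains independent vectors $n,n'$ with $|n||n'|\leq Y$. The number of such pairs in $\Z^m$ is
\[
\ll\sum_{0<|n|\leq Y}(Y/|n|)^m\ll Y^m\log Y .
\]
By Lemma \ref{res}, this case accounts for $O(Y^{m+1}\log Y)=O(D^{2+2/m}\log X)$ primes.

Suppose next that $s$ is the reduction of $\tau\in\Sigma\cup\{\infty\}$. Then $\tau\notin Z$, and $\tau$ is not a torsion point because the assertion fails.
So some $\gamma=g_i(\tau)$ is not a root of unity, while $\fV$ divides the non-zero number $\prod_{j\leq D}(\gamma^j-1)$.
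This number has logarithmic height $O(D^2)$, and there are finitely many possible $\gamma$. Hence this case accounts for $O(D^2)$ primes.

Since $\theta(2+2/m)<1$, the total is $o(X/\log X)$.
\end{proof}

\section{Proof of Theorem \ref{aux}}\label{pfaux}

We use the following notation from now on.
\begin{enumerate}
\item $r\geq31$ is a prime, $\zeta=\zeta_r$, $L=\Q(\zeta)$ and $K=\Q(\zeta+\zeta^{-1})$.
\item $h$ is the class number of $L$, and $\sigma_k\in\Gal(L/\Q)$ sends $\zeta$ to $\zeta^k$.
\item $\Phi(x,y)=(x^r+y^r)/(x+y)$.
\item A prime $p$ is \emph{large} if it exceeds a bound depending only on $r$ and $C$. In particular, $p\nmid 2rC$.
\end{enumerate}
For coprime $x,y$, the numbers $x+\zeta^ky$ with $k\in\Z/r\Z$ are pairwise coprime away from $r$.
Also, $\Phi(x,y)$ is odd and positive, and $\ord_r\Phi(x,y)$ is $1$ if $r\mid x+y$ and $0$ otherwise.

\subsection*{Descent}

Let $(x,y,z)$ be a solution of \eqref{eq} with $p$ large. We define positive rational numbers $A,B$ with $AB=C$ as follows.
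A prime $\ell\neq r$ dividing $C$ divides exactly one of $x+y$ and $\Phi(x,y)$. We put the $\ell$-part of $C$ into $A$ in the first case and into $B$ in the second.
At $r$, we set $\ord_rB=\ord_r\Phi(x,y)$ and $\ord_rA=\ord_rC-\ord_rB$. Then
\[
x+y=Az_1^p,\qquad \Phi(x,y)=Bz_2^p,\qquad (x+\zeta y)=\mathfrak c\,\mathfrak a^p ,
\]
with non-zero integers $z_1,z_2$ and ideals $\mathfrak a,\mathfrak c$ of $\mathcal O_L$, where $\mathfrak c$ divides $rC$.
We call $(A,B,\mathfrak c)$ the \emph{type} of the solution. The possible types lie in a finite set which does not depend on $p$.

For each type, fix a generator $\beta$ of $\mathfrak c^h$, and define
\[
g_0(t)=\frac{A^{r-1}}{B}\cdot\frac{\Phi(t,1)}{(t+1)^{r-1}},\qquad
g_k(t)=\sigma_k(\bar\beta/\beta)\left(\frac{t+\zeta^k}{t+\zeta^{-k}}\right)^h\quad(k\in(\Z/r\Z)^\times).
\]
Note that $g_{-k}=g_k^{-1}$. The $m=(r+1)/2$ functions $g_0,g_1,\dots,g_{(r-1)/2}$ have the form \eqref{gi} with $Z=-\mu_r$, and their divisors are linearly independent.

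\begin{Lem}\label{power}
For a solution of the given type, each $g_k(x/y)$ is a $p$-th power in $L^\times$.
\end{Lem}

\begin{proof}
We have $g_0(x/y)=(z_2/z_1^{r-1})^p$.
Let $\alpha$ generate $\mathfrak a^h$. Then $(x+\zeta y)^h=\varepsilon\beta\alpha^p$ for a unit $\varepsilon$, so $g_1(x/y)=(\varepsilon/\bar\varepsilon)(\alpha/\bar\alpha)^p$.
The quotient $\varepsilon/\bar\varepsilon$ is a root of unity of order dividing $2r$, hence a $p$-th power. Now apply $\sigma_k$.
\end{proof}

\subsection*{Torsion points}

The next lemma uses the conjugation argument of Ihara, Serre and Tate for torsion points on curves; compare \cite{BS}.

\begin{Lem}\label{unity}
Let $\varphi\in\bar\Q(X)$ have degree at most $2$. Suppose that $\varphi(1)=1$ and that $\varphi(\eta)$ is a root of unity for every $\eta\in\mu_r$.
Then $\varphi$ has no zero or pole in $\bar\Q^\times$.
\end{Lem}

\begin{proof}
Let $\mu_N$ be the group generated by $\mu_r$ and $\varphi(\mu_r)$.

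Suppose that $4\mid N$. Choose $\sigma\in G_\Q$ which acts on $\mu_N$ by $\eta\mapsto\eta^{1+N/2}=\pm\eta$. It fixes $\mu_r$.
So the function $(\varphi^\sigma/\varphi)^2$ takes the value $1$ on $\mu_r$. It has degree at most $8<r$, so it is constant.
Evaluating at $1$ gives $\varphi^\sigma=\varphi$. Then $\sigma$ fixes $\varphi(\mu_r)$ pointwise, and hence $\mu_N$, which is false.

Thus $4\nmid N$. Choose $\sigma\in G_\Q$ which squares the elements of odd order in $\mu_N$. Then $\sigma(\eta)=\pm\eta^2$ for all $\eta\in\mu_N$.
So the function $\bigl(\varphi^\sigma(X^2)/\varphi(X)^2\bigr)^2$ takes the value $1$ on $\mu_r$. It has degree at most $16<r$, and therefore $\varphi^\sigma(X^2)=\pm\varphi(X)^2$.
If $\varphi$ has $e$ distinct zeros and poles in $\bar\Q^\times$, then the left side has $2e$ and the right side has $e$. Hence $e=0$.
\end{proof}

\begin{Prop}\label{torsion}
Every torsion point for the type $(A,B,\mathfrak c)$ has the form $(a:b)$, where $a,b$ are coprime integers with $a+b=A$ and $\Phi(a,b)=B$.
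In particular, $a^r+b^r=C$.
\end{Prop}

\begin{proof}
The group $G_\Q$ fixes $g_0$ and permutes the $g_k$ with $k\in(\Z/r\Z)^\times$. So it preserves the set of torsion points.
Suppose that a torsion point $\tau$ is not in $\mathbb P^1(\Q)$, and let $\tau'\neq\tau$ be a conjugate. Put
\[
\varphi(X)=\frac{(\tau+X)(\tau'X+1)}{(\tau X+1)(\tau'+X)} .
\]
Then $\varphi(1)=1$, and $\varphi(\zeta^k)^h=g_k(\tau)/g_k(\tau')$ is a root of unity for $k\neq0$.
Since $\tau\notin\{0,\pm1,\tau'\}$, the function $\varphi$ has a zero at $-\tau\in\bar\Q^\times$. This contradicts Lemma \ref{unity}.

So a torsion point is $(a:b)$ with coprime integers $a,b$. It is not $-1$, so we may take $a+b>0$.
The value of $g_0$ there is a positive root of unity, which gives
\[
\Phi(a,b)/(a+b)^{r-1}=B/A^{r-1}.
\]
We compare valuations. At a prime $\ell\neq r$, the four numbers are integral, and on each side at most one is a non-unit. Hence $\ord_\ell\Phi(a,b)=\ord_\ell B$.
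At $r$, the valuations of $\Phi(a,b)$ and $B$ lie in $\{0,1\}$ and are congruent modulo $r-1$, so they agree too.
Thus $\Phi(a,b)=B$ and $a+b=A$.
\end{proof}

\subsection*{The Frey curve}

Proposition \ref{order} says nothing when $x/y$ reduces to a point of $Z$, that is, when $v\mid x^r+y^r$. To exclude this we need the following known results.

\begin{Thm}\label{mod}
Let $E$ be an elliptic curve over $K$.
\begin{enumerate}
\item \textup{(\cite[Theorem 1.2]{Yo}; the field $K$ is abelian and unramified at $3,5,7$.)} The curve $E$ is modular.
\item \textup{(\cite[Theorem 6]{FS}.)} If $p$ is large and $E$ is semistable at all primes above $p$, then $\bar\rho_{E,p}$ is irreducible.
\item \textup{(Fujiwara, Jarvis, Rajaei; see \cite[Theorem 7]{FS}.)} Suppose in addition that $p$ divides the valuation of the minimal discriminant at all primes above $p$.
Then $\bar\rho_{E,p}$ arises from a Hilbert newform over $K$ of parallel weight $2$.
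Its level is the conductor of $E$ with those multiplicative primes removed at which $p$ divides the valuation of the minimal discriminant.
\end{enumerate}
\end{Thm}

All newforms below are over $K$, of parallel weight $2$ and trivial character.
For such a form $f$, all conjugates of $a_\fq(f)$ have absolute value at most $2\sqrt{N\fq}$ \cite{Bl}.
We fix an embedding $\bar\Q\subset\bar\Q_3$ and write $\rho_f:G_K\to\GL_2(\bar\Q_3)$ for the associated representation.
The Zariski closure of its image is the normalizer of a maximal torus if $f$ has CM, and $\GL_2$ otherwise \cite[Appendix B]{Ne}.
We also use the following form of the Chebotarev density theorem, which goes back to Serre.

\begin{Lem}[{see \cite[Theorem 3]{Ra}}]\label{cheb}
Let $\rho:G_K\to\GL_n(\bar\Q_3)$ be continuous and finitely ramified, and let $G$ be the Zariski closure of its image.
Let $\Psi$ be a regular class function on $G$ which vanishes identically on no connected component.
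Then the set of primes $v\equiv1\bmod r$ such that $\Psi(\rho(\Frob_\fv))=0$ for some $\fv\mid v$ is thin.
\end{Lem}

Following Freitas \cite{Fr1}, put $\omega_j=\zeta^j+\zeta^{-j}$ and $f_j=x^2+\omega_jxy+y^2$, so that $f_0=(x+y)^2$ and $N_{K/\Q}(f_1)=\Phi(x,y)$. The numbers
\[
F_0=(\omega_1-\omega_2)f_0,\qquad F_1=(\omega_2-\omega_0)f_1,\qquad F_2=(\omega_0-\omega_1)f_2
\]
have sum zero. Away from $r$, the differences $\omega_i-\omega_j$ occurring here are units and the $F_j$ are pairwise coprime. The curve
\[
E_{x,y}:\quad Y^2=X(X-F_0)(X+F_1)
\]
over $K$ has $c_4=16(F_0^2+F_0F_1+F_1^2)$ and $\Delta=16(F_0F_1F_2)^2$.

\begin{Prop}\label{frey}
There is a finite set $\mathcal F$ of newforms, with levels supported above $2rC$ and with $a_\fq(f)\in\Z$ for $\fq\nmid 2rC$, such that the following holds for large $p$.
For every solution of \eqref{eq}, the representation $\bar\rho_{E_{x,y},p}$ is irreducible and arises from some $f\in\mathcal F$.
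Moreover, if a prime $\ell\nmid 2rCp$ divides $z$, then
\begin{equation}\label{mult}
a_\fq(f)\equiv\pm(N\fq+1)\bmod p\qquad\text{for some }\fq\mid\ell .
\end{equation}
\end{Prop}

\begin{proof}
Let $\fq\nmid 2rC$. The given model of $E=E_{x,y}$ is minimal and semistable at $\fq$, and it is multiplicative exactly when $\fq\mid f_0f_1f_2$.
The factors of $Cz^p=(x+y)f_1\cdots f_{(r-1)/2}$ are pairwise coprime at $\fq$, so $p\mid\ord_\fq\Delta$.
The conductor exponents of $E$ above $2rC$ are bounded in terms of $K$.
By Theorem \ref{mod}, $\bar\rho_{E,p}$ is irreducible and arises from a newform $f$ of bounded level supported above $2rC$.

For $\fq\nmid 2rCp$, the eigenvalue $a_\fq(f)$ is congruent, modulo a prime above $p$, to $a_\fq(E)$ if $E$ has good reduction at $\fq$ and to $\pm(N\fq+1)$ otherwise.
In both cases this is a rational integer bounded in terms of $\fq$. So a form with some $a_\fq(f)\notin\Z$ occurs for only finitely many $p$, and we discard it.

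Finally, a prime $\ell$ as in the statement divides $x+y$ or $N_{K/\Q}(f_1)$. So $E$ is multiplicative at some $\fq\mid\ell$, which gives \eqref{mult}.
\end{proof}

\begin{Cor}\label{cusp}
\begin{enumerate}
\item A fixed prime $\ell\nmid 2rC$ does not divide $z$ for any solution of \eqref{eq}, once $p$ is large in terms of $r$, $C$ and $\ell$.
\item There is a thin set $\mathcal V_0$ such that, for large $p$, no auxiliary prime $v\notin\mathcal V_0$ for $p$ divides $x^r+y^r$ for any solution of \eqref{eq}.
\end{enumerate}
\end{Cor}

\begin{proof}
Part (1) follows from \eqref{mult}, because $|a_\fq(f)|<N\fq+1$.

For (2), suppose that an auxiliary prime $v$ divides $x^r+y^r$. As $v>p$ is large, $v\nmid 2rC$ and $v\mid z$. Also, $v$ splits completely in $K$.
By \eqref{mult}, we have $a_\fv(f)\equiv\pm2\bmod p$ for some $f\in\mathcal F$ and $\fv\mid v$.
Since $2\sqrt v+2<p$, it follows that $a_\fv(f)=\pm2$.

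The Zariski closure of the image of $\rho_f$ contains the scalars, so $\tr^2-4$ vanishes identically on none of its components.
By Lemma \ref{cheb}, these $v$ lie in a thin set depending only on $\mathcal F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{aux}]
Since $m=(r+1)/2\geq16$, we have
\[
0.47<8/17\leq m/(2m+2).
\]
Apply Proposition \ref{order} with $\theta=0.47$ to $g_0,\dots,g_{(r-1)/2}$, for each of the finitely many types.
Let $\mathcal V$ be the union of $\mathcal V_0$ and the resulting thin sets.

Let $p$, $v$ and $(x,y,z)$ be as in the statement. Choose $\fV\mid v$, and let $s$ be the reduction of $(x:y)$.
By Corollary \ref{cusp}, $v\nmid x^r+y^r$. So $s$ is not the reduction of a point of $Z$, and the $g_k(x/y)$ are units at $\fV$.
As $v$ splits completely in $L$, Lemma \ref{power} shows that all $g_k(s)$ lie in $(\F_v^\times)^p$. This group has order at most $v^{0.47}$.

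By Proposition \ref{order}, $s$ is the reduction of a torsion point for the type of the solution.
By Proposition \ref{torsion}, this point is $(a:b)$ with $a,b$ coprime and $a^r+b^r=C$. Hence $bx\equiv ay\bmod v$.
The last assertion follows from $\ord_r\Phi(a,b)=\ord_rB=\ord_r\Phi(x,y)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{pfmain}

Auxiliary primes are smaller than $p^2$, so they lie beyond the range of the Bombieri--Vinogradov theorem. We use the following case of Mikawa's theorem.
Here $\pi(Y;q,1)$ is the number of primes $v\leq Y$ with $v\equiv1\bmod q$, and $\phi$ is Euler's function.

\begin{Thm}[\cite{Mi}]\label{mikawa}
For each $\kappa>32/17$ there is an integer $n\geq 2$ with the following property.
For every $Q\geq n$, all but at most $nQ/(\log Q)^2$ integers $q\in(Q,2Q]$ satisfy
\[
\pi(q^\kappa;q,1)\geq\frac{q^\kappa}{n\,\phi(q)\log q}.
\]
\end{Thm}

\begin{Prop}\label{exist}
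Let $\mathcal W$ be a thin set. Then almost every prime $p$ has an auxiliary prime outside $\mathcal W$.
\end{Prop}

\begin{proof}
A single value of $\kappa$ produces too few primes, so we first make Theorem \ref{mikawa} uniform in $\kappa$.
Note that $32/17<1.883<1.886<1/0.53$.
Let $I_n$ be the set of $\kappa\in[1.883,1.886]$ for which the theorem holds with the integer $n$.
These sets cover the interval. By the Baire category theorem, some $I_n$ is dense in a non-empty open subinterval $I$.
Fix this $n$. Implied constants below depend on $r$, $n$ and $I$.

Let $\mathcal P$ be the set of primes all of whose auxiliary primes lie in $\mathcal W$.
For a large power of two $P$, put $\mathcal P_P=\mathcal P\cap(P,2P]$.
Let $\mathcal W_P\subset\mathcal W$ be the set of primes auxiliary for some $p\in\mathcal P_P$, and let $N_P(Y)$ be the number of its elements up to $Y$.
A prime $v$ is auxiliary for at most one $p$, because $p\mid v-1$ and $p>\sqrt v$. In particular, the sets $\mathcal W_P$ are disjoint.

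Take $\kappa\in I_n$, $Q=rP$ and $Y=(2Q)^\kappa$.
For $p\in\mathcal P_P$, every prime counted by $\pi((rp)^\kappa;rp,1)$ is at most $Y$ and is auxiliary for $p$. So Theorem \ref{mikawa} gives
\begin{equation}\label{count}
N_P(Y)\geq c\left(\#\mathcal P_P-\frac{nQ}{(\log Q)^2}\right)\frac{Y}{P\log P}
\end{equation}
for a constant $c>0$. The left side is non-decreasing in $Y$ and the right side is continuous.
Approximating from below by elements of $I_n$, we see that \eqref{count} holds for all $Y=(2Q)^\kappa$ with $\kappa\in I$.

This range of $Y$ has measure $\gg\log P$ with respect to $dY/Y$. Since
\[
\sum_{v\in\mathcal W_P}\frac1v=\int_1^\infty N_P(Y)\frac{dY}{Y^2},
\]
we obtain
\[
\frac{\#\mathcal P_P}{P}\ll\frac1{(\log P)^2}+\sum_{v\in\mathcal W_P}\frac1v .
\]
Summing over the powers of two $P\leq X$ gives
\[
\sum_{p\in\mathcal P,\ p\leq X}\frac1p\ll1+\sum_{v\in\mathcal W,\ v\leq4X^2}\frac1v=o(\log\log X).
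\]
Hence $\mathcal P$ has Dirichlet density zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal V$ be as in Theorem \ref{aux}. By Proposition \ref{exist}, almost every $p$ has an auxiliary prime outside $\mathcal V$.
If \eqref{eq} had a solution for a large such $p$, Theorem \ref{aux} would give coprime $a,b$ with $a^r+b^r=C$, contrary to the hypothesis.
\end{proof}

\section{Proof of Theorem \ref{mainone}}\label{pfmainone}

In this section $C=1$. The only integer solutions of $a^r+b^r=1$ are $(1,0)$ and $(0,1)$.
In particular, a non-trivial solution of \eqref{eq} has $|z|>1$.
Theorem \ref{aux} and Proposition \ref{exist} now give:

\begin{Cor}\label{xy}
Let $\mathcal W$ be a thin set. For almost all $p$, there is an auxiliary prime $v\notin\mathcal W$ such that every solution of $x^r+y^r=z^p$ satisfies $v\mid xy$, $v\nmid z$ and $r\nmid z$.
\end{Cor}

\begin{proof}[Proof of Theorem \ref{mainone} (1)]
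It remains to show that $z$ is odd. Put $E_0=E_{1,0}=E_{0,1}$.
For this curve the $F_j$ are units above $2$, so it has potentially good reduction there.

Let $\mathcal F'\subset\mathcal F$ consist of the forms which are twists of Steinberg at some $\fq\mid2$. Such a form $f$ has no CM.
Let $G$ be the Zariski closure of the image of $\rho_f\oplus\rho_{E_0,3}$.
By local-global compatibility \cite{Ta}, an open subgroup of the inertia group $I_\fq$ acts trivially on the second summand and through a non-trivial unipotent group on the first.
The group $G\cap(\GL_2\times1)$ is normalized by the first projection of $G$, which is $\GL_2$. So it contains $\SL_2\times1$.
By Lemma \ref{cheb}, the primes $v\equiv1\bmod r$ with $a_\fv(f)=a_\fv(E_0)$ for some $f\in\mathcal F'$ and $\fv\mid v$ form a thin set $\mathcal W$.

Take a large $p$ and a prime $v$ as in Corollary \ref{xy}. Suppose that a solution has $z$ even, and let $f\in\mathcal F$ be attached to $E=E_{x,y}$.
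Since $\Phi(x,y)$ is odd, for $\fq\mid2$ we have
\[
\ord_\fq j_E=8-4p\ord_2z .
\]
This is negative and prime to $p$. By the theory of the Tate curve, $p$ divides the order of $\bar\rho_{E,p}(I_\fq)$.
For a form in $\mathcal F\setminus\mathcal F'$, the group $I_\fq$ acts on the $p$-adic representations through a finite quotient independent of $p$.
As $p$ is large, $f\in\mathcal F'$.

Since $v\mid xy$, the numbers $f_0,f_1,f_2$ are congruent modulo $v$ to the same non-zero square.
So $E$ and $E_0$ have isomorphic good reductions at $\fv\mid v$, and $a_\fv(f)\equiv a_\fv(E_0)\bmod p$.
As $4\sqrt v<p$, the two sides are equal. This contradicts $v\notin\mathcal W$.
\end{proof}

For the second part, we collect the properties of Kraus' curve that we need.

\begin{Thm}[{\cite[\S\S3--8]{BCDF2}}]\label{bcdf}
There is an ideal $\fn$ of $\mathcal O_K$, supported above $2r$ and depending only on $r$, with the following property.
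Let $(x,y,z)$ be a non-trivial solution of $x^r+y^r=z^p$ with $p$ large, $2\mid x$ and $y\equiv1\bmod4$. Put $J=J(x,y)$.
\begin{enumerate}
\item There is an embedding $K\subset\End_K(J)\otimes\Q$. It gives a compatible system of $2$-dimensional representations of $G_K$ with cyclotomic determinant and Frobenius traces $a_\fq(J)\in\mathcal O_K$.
\item At $\fq\nmid2r$, the curve \eqref{kraus} has good reduction if $\fq\nmid z$, and $J$ has multiplicative reduction if $\fq\mid z$.
\item For $\fp\mid p$, the representation $\bar\rho_{J,\fp}$ is finite at all primes above $p$, and its conductor away from $p$ divides $\fn$.
\item The variety $J/K$ is modular. If $\bar\rho_{J,\fp}$ is irreducible, it arises from a newform of level dividing $\fn$.
\end{enumerate}
\end{Thm}

In the next two lemmas, $J$ is as in this theorem. Let $\mathcal G$ be the finite set of newforms of level dividing $\fn$. It is stable under Galois conjugation of the eigenvalues.

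\begin{Lem}\label{irred}
For large $p$, the representation $\bar\rho_{J,\fp}$ is irreducible for every $\fp\mid p$.
\end{Lem}

\begin{proof}
This is the usual argument with units. Suppose that a character $\chi:G_K\to\F_\fp^\times$ occurs in $\bar\rho_{J,\fp}$.
The prime $p$ is unramified in the Galois field $K$.
By Raynaud's theorem \cite{Ray}, the restriction of $\chi$ to each inertia group above $p$ is a product of the fundamental characters of level $[\F_\fp:\F_p]$, with exponents $0$ or $1$.
Class field theory then gives $e_\tau\in\{0,1\}$, for $\tau\in\Gal(K/\Q)$, such that
\[
\prod_\tau\tau(\varepsilon)^{e_\tau}\equiv1\bmod\fp
\]
for all totally positive units $\varepsilon\equiv1\bmod\fn$.
For each non-constant tuple $(e_\tau)$, Dirichlet's unit theorem provides such an $\varepsilon$ for which the product is not $1$. So $(e_\tau)$ is constant when $p$ is large.

Replacing $\chi$ by the other constituent if necessary, we may assume that $\chi$ is unramified above $p$.
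Its order then divides the narrow ray class number $h_\fn$.
Take $\fq\mid3$. By Corollary \ref{cusp} (1), $J$ has good reduction at $\fq$.
The polynomials $X^2-a_\fq(J)X+N\fq$ and $X^{h_\fn}-1$ have a common root modulo $\fp$.
By the Weil bounds, their resultant is non-zero and has bounded norm. This is impossible for large $p$.
\end{proof}

\begin{Lem}\label{oneform}
For large $p$, there is $g\in\mathcal G$ with eigenvalues in $\mathcal O_K$ such that
\[
a_\fq(g)\equiv a_\fq(J)\bmod p\mathcal O_K\qquad\text{for all }\fq\nmid2rpz .
\]
\end{Lem}

\begin{proof}
Fix a finite set $S$ of primes not dividing $2r$ such that the eigenvalues at $S$ distinguish the members of $\mathcal G$.
By Corollary \ref{cusp} (1), $J$ has good reduction at $S$.

Let $\fp\mid p$, and let $\mathfrak P$ be a prime of $\bar\Z$ above $\fp$.
By Lemma \ref{irred} and Theorem \ref{bcdf}, after a Galois conjugation we find $g_\fp\in\mathcal G$ with $a_\fq(g_\fp)\equiv a_\fq(J)\bmod\mathfrak P$ for all $\fq\nmid2rpz$.
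For $\fq\in S$, the difference of the two sides lies in a finite set independent of $p$. So it is zero when $p$ is large.
By the choice of $S$, the form $g=g_\fp$ is independent of $\fp$ and is fixed by $\Gal(\bar\Q/K)$.
The congruence thus holds modulo every $\fp\mid p$, and $p$ is unramified in $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainone} (2)]
Let $J_0$ be the Jacobian of $Y^2=X^r+1$. It has CM by $L$.
Let $g\in\mathcal G$ have no CM, and let $G$ be the Zariski closure of the image of $\rho_g\oplus\rho_{J_0,3}$.
The derived group of its identity component is $\SL_2\times1$.
For $(M,M')\in G$, let $\Psi(M,M')$ be the resultant of the characteristic polynomials of $M^2$ and $M'^2$.
This function vanishes identically on no coset of $\SL_2\times1$.
Let $\mathcal W$ be the union, over these $g$, of the thin sets given by Lemma \ref{cheb}.

Take a large $p$ for which part (1) holds and for which Corollary \ref{xy} provides a prime $v\notin\mathcal W$. Almost all primes are of this kind.
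Let $(x,y,z)$ be a normalized non-trivial solution, let $g$ be as in Lemma \ref{oneform}, and let $\fv\mid v$.
The element $a_\fv(g)-a_\fv(J)$ lies in $p\mathcal O_K$, and its conjugates have absolute value at most $4\sqrt v<p$. Hence
\[
a_\fv(g)=a_\fv(J).
\]
Since $v\mid xy$, the curve \eqref{kraus} reduces modulo $v$ to $Y^2=X^r+c^r$, with $c=y$ or $c=-x$. This is a quadratic twist of $Y^2=X^r+1$.
So the eigenvalues of $\rho_g(\Frob_\fv)$ are, up to sign, eigenvalues of $\rho_{J_0,3}(\Frob_\fv)$.
As $v\notin\mathcal W$, the form $g$ has CM.

Each $\bar\rho_{J,\fp}$ is irreducible by Lemma \ref{irred}, and it is absolutely irreducible because it is odd.
It arises from $g$, so over $\bar\F_p$ it is induced from a character of a quadratic extension of $K$.
Its image therefore lies in the normalizer of a Cartan subgroup.

It remains to determine the endomorphisms of $J$.
The CM type of $J_0$ is $\{1,\dots,(r-1)/2\}\subset(\Z/r\Z)^\times$, and its stabilizer is trivial.
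Indeed, an element $k$ of the stabilizer lies in this set. If $k\geq2$, then the least multiple of $k$ exceeding $(r-1)/2$ is smaller than $r$ and is $k$ times an element of the set, a contradiction.

Let $\pi\in L$ be the Frobenius endomorphism of the reduction of $J_0$ at a prime of $L$ above $v$.
As $v$ splits completely in $L$, the Shimura--Taniyama formula shows that the ideal $(\pi^n)$ has trivial stabilizer in $\Gal(L/\Q)$ for every $n\geq1$.
Thus $\Q(\pi^n)=L$ for all $n$, and by Tate's theorem the geometric endomorphism algebra of this reduction is $L$.
The reduction of $J$ is geometrically isomorphic to it, so $\End_{\bar K}(J)\otimes\Q$ is $K$ or $L$.
Now $|z|>1$ and $z$ is prime to $2r$, so $J$ has multiplicative reduction at some prime and cannot have CM.
Hence $\End_{\bar K}(J)\otimes\Q=K$.
\end{proof}

\begin{thebibliography}{BCDF2}

\bibitem[AH]{AH} L. M. Adleman and D. R. Heath-Brown, \emph{The first case of Fermat's last theorem}, Invent. Math. 79 (1985).

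\bibitem[BS]{BS} F. Beukers and C. J. Smyth, \emph{Cyclotomic points on curves}, in Number Theory for the Millennium I, A K Peters, 2002.

\bibitem[BCDF1]{BCDF1} N. Billerey, I. Chen, L. Dieulefait and N. Freitas, \emph{A multi-Frey approach to Fermat equations of signature $(r,r,p)$}, arXiv:1703.06530.

\bibitem[BCDF2]{BCDF2} N. Billerey, I. Chen, L. Dieulefait and N. Freitas, \emph{On Darmon's program for the generalized Fermat equation, I}, arXiv:2205.15861.

\bibitem[Bl]{Bl} D. Blasius, \emph{Hilbert modular forms and the Ramanujan conjecture}, in Noncommutative Geometry and Number Theory, Vieweg, 2006.

\bibitem[BMZ]{BMZ} E. Bombieri, D. Masser and U. Zannier, \emph{Intersecting a curve with algebraic subgroups of multiplicative groups}, Int. Math. Res. Not. 1999, no. 20.

\bibitem[CPV]{CPV} P.-J. Cazorla Garc\'ia, A. Pacetti and L. Villagra-Torcomian, \emph{Trivial solutions in generalized Fermat equations}, arXiv:2611.10667.

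\bibitem[CKSZ]{CKSZ} M.-C. Chang, B. Kerr, I. E. Shparlinski and U. Zannier, \emph{Elements of large order on varieties over prime finite fields}, J. Th\'eor. Nombres Bordeaux 26 (2014).

\bibitem[Da]{Da} H. Darmon, \emph{Rigid local systems, Hilbert modular forms, and Fermat's last theorem}, Duke Math. J. 102 (2000).

\bibitem[Fo]{Fo} \'E. Fouvry, \emph{Th\'eor\`eme de Brun--Titchmarsh; application au th\'eor\`eme de Fermat}, Invent. Math. 79 (1985).

\bibitem[Fr1]{Fr1} N. Freitas, \emph{Recipes to Fermat-type equations of the form $x^r+y^r=Cz^p$}, Math. Z. 279 (2015).

\bibitem[Fr2]{Fr2} N. Freitas, \emph{On Fermat-type equations of signature $(r,r,p)$}, arXiv:2609.32509.

\bibitem[FN]{FN} N. Freitas and F. Najman, \emph{Two results on $x^r+y^r=dz^p$}, Proc. Amer. Math. Soc. 152 (2024).

\bibitem[FS]{FS} N. Freitas and S. Siksek, \emph{The asymptotic Fermat's Last Theorem for five-sixths of real quadratic fields}, Compos. Math. 151 (2015).

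\bibitem[KMS]{KMS} B. Kerr, J. Mello and I. E. Shparlinski, \emph{On elements of large order of elliptic curves and multiplicative dependent images of rational functions over finite fields}, Illinois J. Math. 65 (2021).

\bibitem[Kr]{Kr} A. Kraus, \emph{Sur l'\'equation $a^3+b^3=c^p$}, Experiment. Math. 7 (1998).

\bibitem[Leg]{Leg} \emph{Legendre descent for generalized Fermat equations}, arXiv:2612.35775.

\bibitem[Mi]{Mi} H. Mikawa, \emph{On primes in arithmetic progressions}, Tsukuba J. Math. 25 (2001).

\bibitem[MPV]{MPV} D. Mocanu, A. Pacetti and L. Villagra Torcomian, \emph{On modularity of totally real rank 2 hypergeometric motives and Darmon's program}, arXiv:2612.18507.

\bibitem[Ne]{Ne} J. Nekov\'a\v{r}, \emph{Level raising and anticyclotomic Selmer groups for Hilbert modular forms of weight two}, Canad. J. Math. 64 (2012).

\bibitem[Ra]{Ra} C. S. Rajan, \emph{On strong multiplicity one for $l$-adic representations}, Int. Math. Res. Not. 1998, no. 3.

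\bibitem[Ray]{Ray} M. Raynaud, \emph{Sch\'emas en groupes de type $(p,\dots,p)$}, Bull. Soc. Math. France 102 (1974).

\bibitem[Ta]{Ta} R. Taylor, \emph{On Galois representations associated to Hilbert modular forms}, Invent. Math. 98 (1989).

\bibitem[Yo]{Yo} S. Yoshikawa, \emph{Modularity of elliptic curves over abelian totally real fields unramified at 3, 5, and 7}, J. Th\'eor. Nombres Bordeaux 30 (2018).

\end{thebibliography}

\end{document}
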